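\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\defterm}[1]{\textbf{#1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Cc}{C^\infty_{\mathrm{c}}}
\newcommand{\Cloc}{C^\infty_{\mathrm{loc}}(\Omega)}

\newtheoremstyle{TheoremStyle}{3pt}{3pt}{}{}{\bf}{:}{.5em}{}
\theoremstyle{TheoremStyle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
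\newtheorem{remark}[theorem]{Remark}

\title{Classical KMS States and the Ergodic Hypothesis\\
for Generic Lattice Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study infinite lattices of classical spins with values in a compact
regular unimodular Poisson manifold, for instance a compact symplectic
one. We prove that, in every dimension and for a Baire generic
nearest-neighbour interaction of class $C^1$, every translation
invariant stationary state of finite specific entropy is a mixture of
classical KMS states. This is Boltzmann's ergodic hypothesis in infinite
volume, for a Hamiltonian dynamics without noise. As consequences we
obtain approach to equilibrium in time average for generic interactions,
and we derive the KMS condition from stability, with no clustering
assumption, for systems such as the classical Heisenberg model.
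\end{abstract}

\tableofcontents

\section{Introduction}

Thermal equilibrium of a classical system can be expressed through its
Poisson bracket. A state $\varphi$ satisfies the classical KMS condition
for the vector field $X$ at inverse temperature $\beta$ if
\begin{align*}
  \varphi(\{f,g\})=\beta\varphi(gX(f))
\end{align*}
for all observables $f,g$. For infinite particle systems this condition
was investigated in \cite{GV75,AGGL76,AGGLM77}. Drago and Waldmann
\cite{DW} studied its solutions on finite-dimensional Poisson manifolds
and showed, among other things, that they are invariant under $X$ and
persist under Hamiltonian perturbations. Drago and van de Ven \cite{DV}
then proved that, for a lattice of spins in a compact symplectic
manifold, the KMS states are the Gibbs states.

These results do not explain why the dynamics should select the KMS
states. For that one needs a converse to their invariance. There is none
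in finite dimensions, where every function of the energy is a stationary
density. In infinite volume one expects that every translation invariant
stationary state of finite specific entropy is a mixture of KMS states.
This statement is known as \defterm{Boltzmann's ergodic hypothesis}, or
macroscopic ergodicity. It is the input needed to derive the Euler
equations by the relative entropy method \cite{OVY93}. It fails for
models with additional conservation laws, so it can hold at best for
typical interactions.

Three kinds of partial result are known. Gurevich and Suhov \cite{GS75}
treated stationary states which are assumed in advance to be Gibbs
states for some potential. Aizenman, Gallavotti, Goldstein and Lebowitz
\cite{AGGL76}, following \cite{HKT74}, derived the KMS condition from
stability under local perturbations together with strong clustering in
time. Finally, the hypothesis has been proved after adding a
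conservative noise to the dynamics \cite{FFL94,LO96}, see \cite{Ber14}
for a review. We are not aware of a published proof for any autonomous
Hamiltonian lattice system. Recent results on thermalization \cite{Kap26}
concern special time-periodic systems, which have no conserved energy.

In finite dimensions more is known about typical systems. Ergodicity is
generic among volume preserving homeomorphisms by the theorem of Oxtoby
and Ulam \cite{OU41}, and among volume preserving $C^1$ diffeomorphisms
by a recent theorem of Tang and Li \cite{TL26}. It is not generic among
very smooth Hamiltonians \cite{MM74}. These results concern one fixed
measure. In infinite volume the states to be classified are in general
singular with respect to Liouville measure, and they may adapt to
whatever perturbation is made.

Our main result, Theorem~\ref{Thm: main}, establishes the hypothesis for
generic interactions. Let the spins on $\ZZ^d$, $d\geq1$, take values in
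a compact unimodular Poisson manifold of constant positive rank. Then
\emph{for a dense $G_\delta$ set of translation invariant
nearest-neighbour interactions of class $C^1$, Hamilton's equations
define a unique flow, and every translation invariant stationary state
of finite specific entropy is a mixture of KMS states}. There is no
restriction on the temperature, and phase transitions are allowed. It
follows that the time averages of every translation invariant state of
finite specific entropy approach the set of such mixtures.
Corollary~\ref{Cor: stability} deduces that stable states are mixtures
of KMS states for essentially every interaction, generic or not.

The class $C^1$ is the one in which the KMS condition is formulated in
\cite{DV}. A generic interaction in this class has continuous but not
Lipschitz forces, so our theorem is an infinite volume counterpart of
\cite{OU41}. The proof does not cover the $C^2$ topology, and it does
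not decide the hypothesis for any given model.

The proof simulates a noise by a small deterministic perturbation. We
first make the interaction piecewise affine. We then add a term which
gives a pair of neighbouring spins a small energy preserving kick, whose
sign is computed from the fine digits of the pair with the help of a
large table. The table is chosen at random once, and is the same at all
sites. A state of finite specific entropy holds a bounded amount of
information per site about the table, so it cannot bias the signs for
long, provided that the system rarely consults the same part of the
table twice. To prove this last property is the main difficulty.

Several ingredients are borrowed. That a frozen random perturbation acts
as a noise until the orbit returns is the idea behind \cite{KP80}, and
it is also central in \cite{TL26}. The comparison of a forward and a
backward martingale goes back to Lyons and Zheng \cite{LZ88}. Random
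butterfly networks are familiar from card shuffling and cryptography
\cite{MRS09}, and generic uniqueness for continuous vector fields is due
to Orlicz \cite{Orl32}.

In Section~\ref{Sec: properties} we introduce regular stationary states
and reduce the KMS condition to a local identity for two neighbouring
spins. Section~\ref{Sec: generic} proves this identity for generic
interactions. Section~\ref{Sec: examples} applies the results to the
Heisenberg model and to spins in a cosymplectic torus.

\section{Main Properties of Regular Stationary States}
\label{Sec: properties}

Throughout, $(M,\Pi)$ is a compact Poisson manifold without boundary and
of constant positive rank. We assume it to be unimodular and fix a
smooth positive density $\mu$ of mass one which is invariant under all
Hamiltonian flows. We write $X_g(f)=\{f,g\}$. We also fix a finite atlas
of Darboux charts. Their coordinates consist of Casimirs and of
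\defterm{leafwise} coordinates, in which $\Pi$ is constant and
non-degenerate. A leafwise vector is a constant vector in the directions
of the latter.

The configuration space is $\Omega:=M^{\ZZ^d}$. All products of copies
of $\mu$ are again denoted by $\mu$. For $\sigma\in\Omega$ we set
$(\sigma^x)_y:=\sigma_{x+y}$ and $f^x(\sigma):=f(\sigma^x)$. A
\defterm{bond} is a set $\{x,x+e_i\}$, where $e_1,\dots,e_d$ is the
standard basis of $\ZZ^d$. The smooth real functions of finitely many
spins form a Poisson algebra $\Cloc$. An \defterm{interaction} is an
element $\Phi$ of the Banach space $\cB:=C^1(M\times M)^d$. It defines
\begin{align*}
  H_\Lambda(\sigma):=\sum_{\{x,x+e_i\}\subseteq\Lambda}
  \Phi_i(\sigma_x,\sigma_{x+e_i})\,,
  \qquad
  X^\Phi(f):=\{f,H_\Lambda\}\,,
\end{align*}
where $f\in\Cloc$ and the finite set $\Lambda$ is large enough. We call
the component of $X^\Phi$ at a site the velocity of that site. A
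\defterm{state} is a Borel probability measure on $\Omega$, and states
carry the weak* topology. The marginal of $\varphi$ on $M^\Lambda$ is
$\varphi_\Lambda$, and $\Ent$ denotes relative entropy.

\begin{definition}\label{Def: states}
Let $\Phi\in\cB$ and let $\varphi$ be a state.
\begin{enumerate}
\item $\varphi$ is an \defterm{$(X^\Phi,\beta)$-KMS state}, where
$\beta\in\RR$, if
\begin{align}\label{Eq: KMS}
  \varphi(\{f,g\})=\beta\varphi(gX^\Phi(f))
  \qquad\forall f,g\in\Cloc\,.
\end{align}
It is a \defterm{mixture of KMS states} if it is the barycentre of a
probability measure carried by the translation invariant states which
are $(X^\Phi,\beta)$-KMS for some $\beta$.
\item $\varphi$ is \defterm{stationary} if $\varphi(X^\Phi(f))=0$ for
all $f\in\Cloc$.
\item $\varphi$ is \defterm{$K$-regular} if it is translation invariant
and $\Ent(\varphi_\Lambda|\mu)\leq K|\Lambda|$ for all cubes $\Lambda$.
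It is \defterm{regular} if it is $K$-regular for some $K$.
\end{enumerate}
The set of $K$-regular stationary states is denoted by $\cS_K(\Phi)$.
\end{definition}

Thus regular means translation invariant with finite specific entropy,
as in \cite{FFL94}; the word has a different meaning in \cite{DW}. Every
KMS state is stationary: take $g=1$ in Equation~\eqref{Eq: KMS} if
$\beta\neq0$, and let $g$ approximate $H_\Lambda$ if $\beta=0$. Since
relative entropy is lower semicontinuous,
\begin{align}\label{Eq: closed graph}
  \Phi_n\to\Phi\,,\quad\varphi_n\in\cS_K(\Phi_n)\,,\quad
  \varphi_n\to\varphi
  \qquad\Longrightarrow\qquad\varphi\in\cS_K(\Phi)\,.
\end{align}
In particular $\cS_K(\Phi)$ is compact. It always contains $\mu$.

\begin{remark}[Symplectic manifolds]\label{Rmk: symplectic}
If $M$ is connected and symplectic, the $(X^\Phi,\beta)$-KMS states are
exactly the Gibbs states of $\beta\Phi$, \textit{cf.}
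\cite[Thm.~1]{DV}. The translation invariant ones are $K$-regular with
$K=4d|\beta|\max_i\|\Phi_i\|_\infty$. We shall use this only in
Section~\ref{Sec: examples}.
\end{remark}

\subsection{Entropy and Propagation Estimates}

We shall repeatedly use the entropy inequality
\begin{align}\label{Eq: entropy inequality}
  \nu(f)\leq\Ent(\nu|\nu_0)+\log\nu_0(e^f)\,,
\end{align}
valid for probability measures $\nu,\nu_0$ and bounded measurable $f$.
For the other standard properties of entropy we refer to
\cite[Ch.~15]{Geo11}. In what follows $V$ is a cube of side $L$,
regarded as a discrete torus. A smooth interaction defines a Hamiltonian
flow $\Psi^V_t$ on $M^V$. This flow preserves $\mu$, and hence the
entropy relative to $\mu$.

\begin{lemma}\label{Lem: rare events}
Let $Z$ be an event which depends on the spins in a cube $\Lambda$ and
satisfies $\mu(Z)\leq\alpha<1$. If $\varphi$ is $K$-regular and $\nu$ is
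a probability measure on $M^V$ with $\Ent(\nu|\mu)\leq K|V|$, then
\begin{align*}
  \varphi(Z)\leq\frac{C_\Lambda(K+1)}{\log(1/\alpha)}\,,
  \qquad
  \frac{1}{|V|}\sum_{x\in V}\nu(\sigma^x\in Z)
  \leq\frac{C_\Lambda(K+1)}{\log(1/\alpha)}\,.
\end{align*}
\end{lemma}
\begin{proof}
For the first bound apply \eqref{Eq: entropy inequality} to
$f=\log(1/\alpha)1_Z$. For the second, split $V$ into at most
$C_\Lambda$ classes, within each of which the translates of $\Lambda$
are disjoint. Apply \eqref{Eq: entropy inequality} to the sum of the
$f^x$ over one class, whose exponential has $\mu$-integral at most
$2^{|V|}$.
\end{proof}

\begin{lemma}\label{Lem: propagation}
Let $\Phi$ be smooth, $\varphi\in\cS_K(\Phi)$, $f\in\Cloc$ and $t\geq0$.
Then
\begin{align*}
  \Big|\varphi(f)-\frac{1}{|V|}\sum_{x\in V}
  \varphi_V(f^x\circ\Psi_t^V)\Big|
  \leq C_f\frac{1+t\|\Phi\|_{C^2}}{L}\,.
\end{align*}
\end{lemma}
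\begin{proof}
Set $R:=t\|\Phi\|_{C^2}$. Iterating the variational equation bounds the
derivative of the spin at $x$ at time $t$ with respect to the initial
spin at $y$ by $\sum_{j\geq|x-y|}(CR)^j/j!\leq e^{eCR-|x-y|}$. Let $X^V$
generate $\Psi^V$. By stationarity
\begin{align*}
  \frac{\dd}{\dd t}\varphi(f^x\circ\Psi^V_t)
  =\varphi\big((X^V-X^\Phi)(f^x\circ\Psi^V_t)\big)\,,
\end{align*}
and the two vector fields differ only at the boundary sites of the cube.
Hence, if $x$ has distance $l$ from the boundary, then
$|\varphi(f^x\circ\Psi_t^V)-\varphi(f)|\leq C_f\min\{1,e^{C'R-l/2}\}$.
For each $l$, the fraction of such sites is at most $2d/L$. Summing over
$l$ gives the claim.
\end{proof}

\subsection{Generic Dynamics}

We call a closed subset of an $n$-dimensional manifold
\defterm{negligible} if its $(n-1)$-dimensional Hausdorff measure
vanishes. The product of a negligible set with a manifold is negligible.
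Let $N_\Phi\subseteq M^{2d+1}$ be the set of configurations of the
origin and its neighbours at which the velocity of the origin is zero.

\begin{lemma}\label{Lem: generic dynamics}
For all $\Phi$ in a dense $G_\delta$ subset of $\cB$ the following hold.
\begin{enumerate}
\item\label{Item: flow} Hamilton's equations have a unique global
solution for every initial configuration, and define a continuous flow
$\Psi_t$ on $\Omega$. This flow maps $K$-regular states to $K$-regular
states with the same energy per site
$\sum_i\varphi(\Phi_i(\sigma_0,\sigma_{e_i}))$.
\item\label{Item: zero set} $N_\Phi$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
\noindent
\begin{description}
\item[\ref{Item: flow}] For smooth $\Phi$, solutions exist and are
unique by Gronwall's inequality. Velocities are bounded, so by the
Arzel\`a--Ascoli theorem solutions for $\Phi_n\to\Phi$ have a
subsequence converging to a solution for $\Phi$. Thus solutions always
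exist. Moreover, the maximal distance during $[-1,1]$ between two
solutions with the same initial value is upper semicontinuous in $\Phi$.
It vanishes on the smooth interactions, hence on a dense $G_\delta$ set.
For $\Phi$ in this set the same compactness shows that the flow is
continuous, and that it is the uniform limit of the flows of any smooth
$\Phi_n\to\Phi$.

Let $\varphi$ be $K$-regular. Evolve $\varphi_V$ with $\Phi_n$ for a
time $t$, extend periodically and average over translations. As
$n,L\to\infty$ the resulting states converge to $\varphi\circ\Psi_t^*$.
By superadditivity and convexity, their entropy on a cube of side $l$ is
at most $KL^d/\lfloor L/l\rfloor^d$. Hence the limit is $K$-regular.
Conservation of the energy on the torus passes to the limit as well.

\item[\ref{Item: zero set}] The compact set $N_\Phi$ depends upper
semicontinuously on $\Phi$. Therefore it is an open condition that its
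Hausdorff content be less than $1/j$, and the property defines a
$G_\delta$ set. To see that it is dense, let $\Phi$ be smooth, embed $M$
in a Euclidean space and add a linear function of $\sigma$ to
$\Phi_1(\sigma,\sigma')$. By parametric transversality, for almost every
such function $N_\Phi$ becomes a submanifold whose codimension is the
rank of $\Pi$. This rank is at least $2$.\qedhere
\end{description}
\end{proof}

\subsection{Relation between the Microcanonical and the KMS Condition}

Given a function $H$ and constant vectors $\xi,\xi'$, we consider the
vector field
\begin{align*}
  Y_{\xi,\xi'}(F):=\partial_\xi H\,\partial_{\xi'}F
  -\partial_{\xi'}H\,\partial_\xi F\,,
\end{align*}
which is divergence free and tangent to the level sets of $H$. Let
$E\subseteq\RR^n$ be a subspace. A locally integrable density $\rho$ is
called \defterm{$E$-microcanonical} on an open set $O\subseteq\RR^n$ if
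$\int\rho\,Y_{\xi,\xi'}(F)=0$ for all $\xi,\xi'\in E$ and $F\in\Cc(O)$.
This is a local property, and it does not mention a temperature.

\begin{lemma}\label{Lem: microcanonical}
Let $H$ be Lipschitz on $O$, with $\partial_\xi H\geq c>0$ almost
everywhere for some $\xi\in E$. Then:
\begin{enumerate}
\item\label{Item: function of H} $\rho$ is $E$-microcanonical if and
only if it is locally a function of $H(x)$ and of the class of $x$ in
$\RR^n/E$.
\item\label{Item: removable} If $N\subset O$ is negligible and $\rho$ is
$E$-microcanonical on $O\setminus N$, then it is so on $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose linear coordinates in which $\xi=\partial_1$ and $E$ is spanned
by $\partial_1,\dots,\partial_l$. By mollification we may allow
Lipschitz test functions. The map $\Theta:=(H,x_2,\dots,x_n)$ is locally
bi-Lipschitz with Jacobian $\partial_1H$. Writing locally
$\rho=\tilde\rho\circ\Theta$ and $F=\tilde F\circ\Theta$ we find
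\begin{align}\label{Eq: straightening}
  \int\rho\,Y_{\partial_1,\partial_j}(F)
  =\int\tilde\rho\,\partial_j\tilde F\,,\qquad 2\leq j\leq l\,.
\end{align}
\begin{description}
\item[\ref{Item: function of H}] The integrals \eqref{Eq: straightening}
all vanish if and only if locally $\rho=g(H,x_{l+1},\dots,x_n)$. Assume
this form and let $i,j\leq l$. If $g$ is smooth, let $G$ be a primitive
in its first argument, evaluated at $(H,x_{l+1},\dots,x_n)$. Then
$\int\rho\,Y_{\partial_i,\partial_j}(F)
=\int(\partial_iG\,\partial_jF-\partial_jG\,\partial_iF)=0$. The general
case follows by approximating $g$ in $L^1$.

\item[\ref{Item: removable}] The projection of $\Theta(N\cap\supp F)$
along $\partial_j$ is a compact null subset of $\RR^{n-1}$. Multiply
$\tilde F$ by functions of the projected variables which vanish near
this set and increase to $1$ on its complement. They commute with
$\partial_j$, so \eqref{Eq: straightening} vanishes by dominated
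convergence. As we have just seen, this suffices.\qedhere
\end{description}
\end{proof}

A \defterm{window} for a finite set $A\subset\ZZ^d$ is a finite set
$\Lambda$ containing all sites within graph distance $2$ of $A$. After
choosing charts from our atlas, we apply the above to $H=H_\Lambda$ and
to the space $E$ of leafwise vectors of the spins in $A$. The vector
fields are then denoted by $Y^\Phi_{\xi,\xi'}$. If the density of
$\varphi_\Lambda$ is $E$-microcanonical near a point of $M^\Lambda$, for
every choice of charts, we say that $\varphi$ is
\defterm{microcanonical for $A$} near that point.

\begin{proposition}\label{Prop: microcanonical implies KMS}
Let $N_\Phi$ be negligible and let $\varphi$ be regular. Suppose that,
for every bond $A$ and every window $\Lambda$, the state $\varphi$ is
microcanonical for $A$ near each point of $M^\Lambda$ at which the spins
are pairwise distinct and the velocity of $A$ is non-zero. Then almost
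every component of $\varphi$ in its ergodic decomposition under
translations is an $(X^\Phi,\beta)$-KMS state for some $\beta\in\RR$.
\end{proposition}
\begin{proof}
We use a distant spin as a thermometer. Let $A$ be a self-avoiding path
from $0$ to $z$, with window $\Lambda$. Outside a negligible subset of
$M^\Lambda$ the spins are pairwise distinct and all sites of $A$ have
non-zero velocity. We claim that $\varphi$ is microcanonical for $A$
near such a point. Indeed, suppose it is so for two subpaths which share
a site, and replace a suitable leafwise coordinate of that site by
$H_\Lambda$. By item~\ref{Item: function of H} of
Lemma~\ref{Lem: microcanonical} the density is independent of the other
leafwise coordinates of both subpaths. Hence $\varphi$ is microcanonical
for their union, and the claim follows by induction. By
item~\ref{Item: removable} of the same lemma, $\varphi$ is then
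microcanonical for $A$ wherever the velocity of $z$ is non-zero.

Write $X:=X^\Phi$. Let $p,p'$ be linear functions of the leafwise
coordinates of $\sigma_0$ in two charts. Let $g,g'\in\Cloc$ be supported
where $\sigma_0$ lies in the respective chart, with $g'\geq0$ and
$X(p')>0$ on $\supp g'$. Let $F_0\in\Cloc$ be independent of $\sigma_0$
and $\sigma_z$. We test with $F=g\,g'^zF_0$ and with the Hamiltonian
vector fields of $p$ and $p'^z$. For large $|z|$ this gives
\begin{align*}
  \varphi\Big(F_0\big[\{p,g\}\,(g'X(p'))^z
  -gX(p)\,\{p',g'\}^z\big]\Big)=0\,.
\end{align*}
By approximation, $F_0$ may be any bounded measurable function of the
spins outside $\{0,z\}$. By the ergodic theorem this includes all
bounded translation invariant functions, up to null sets. Thus the
identity holds with $F_0=1$ for almost every ergodic component $\nu$. By
separability it does so for all $p,p',g,g',z$ at once. Averaging over
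$z$ we obtain
\begin{align*}
  \nu(\{p,g\})\,\nu(g'X(p'))=\nu(gX(p))\,\nu(\{p',g'\})\,.
\end{align*}
Since $\varphi(N_\Phi)=0$, almost every $\nu$ has $\nu(N_\Phi)=0$, and
hence $\nu(g'X(p'))>0$ for some $p',g'$. With
$\beta:=\nu(\{p',g'\})/\nu(g'X(p'))$, Equation~\eqref{Eq: KMS} holds for
$f=p$. By translation invariance it holds for the leafwise coordinates
$p_j$ of any spin. For general $f$ we localize $g$ by a partition of
unity and use
\begin{align*}
  \{f,g\}=\sum_j\{p_j,g\,\partial_{p_j}f\}\,,
  \qquad
  X(f)=\sum_j\partial_{p_j}f\,X(p_j)\,.
\end{align*}
The first identity holds because $\Pi$ is constant and antisymmetric.
\end{proof}

\section{Stationary States for Generic Interactions}
\label{Sec: generic}

We now show that the assumption of
Proposition~\ref{Prop: microcanonical implies KMS} holds generically. By
the Baire theorem it will be enough to verify it approximately, for one
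test function at a time. All bonds are treated alike, so we consider
$\{0,e_1\}$ and call $(\sigma_0,\sigma_{e_1})$ the \defterm{pair}.

\begin{definition}\label{Def: datum}
A \defterm{local datum} consists of:
\begin{enumerate}
\item a window $\Lambda$ for $\{0,e_1\}$ and an open set
$U=\prod_{x\in\Lambda}U_x$, where $U_0$ and $U_{e_1}$ are relatively
compact balls in two given charts, and the closure of each of these two
balls is disjoint from all the other $\overline{U_x}$;
\item linearly independent leafwise vectors $\xi,\xi'$ of the pair, and
a linear function $b$ of its leafwise coordinates with
$b(\xi)=b(\xi')=0$.
\end{enumerate}
We write $Y^\Phi:=Y^\Phi_{\xi,\xi'}$ and $O:=U_0\times U_{e_1}$. We
denote by $\cU\subseteq\cB$ the open set of all $\Phi$ such that
$\partial_\xi H_\Lambda>0$ and $X^\Phi(b)>0$ on $\overline U$.
\end{definition}

Until the proof of Theorem~\ref{Thm: main} we fix a local datum and a
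constant $K$.

\subsection{Piecewise Affine Interactions}

We consider Lipschitz interactions of the form
\begin{align}\label{Eq: piecewise affine}
  \hat\Phi_i(\sigma,\sigma')
  =\sum_jf_{ij}\big(\alpha_{ij}(\sigma)+\alpha'_{ij}(\sigma')\big)
  +\delta_{i1}\zeta(\sigma,\sigma')\,.
\end{align}
The sum is finite, and the $f_{ij}\colon\RR\to\RR$ are continuous and
piecewise affine with finitely many kinks. The functions
$\alpha_{ij},\alpha'_{ij}\in C^\infty(M)$ are affine in the coordinates
on $U_0$ and on $U_{e_1}$. The smooth function $\zeta$ is linear on $O$,
and is supported in a product of two slightly larger balls which still
have the disjointness property of Definition~\ref{Def: datum}. We write
$\hat H,\hat X,\hat Y$ for the objects associated with $\hat\Phi$.
Convolving the $f_{ij}$ with an even mollifier of radius $w$ gives a
smooth interaction $\hat\Phi_w$.

A \defterm{wall function} is a function
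$\ell=\alpha_{ij}(\sigma_x)+\alpha'_{ij}(\sigma_{x+e_i})-t$, where $t$
is a kink of $f_{ij}$. Its zero set is a \defterm{wall}. Both are called
\defterm{inner} if the bond $\{x,x+e_i\}$ meets $\{0,e_1\}$. A
\defterm{cell} is a set of configurations with pair in $O$ which is
obtained by prescribing a strict sign for each inner wall function.
Notice that $\hat\Phi_w$ agrees with $\hat\Phi$ on a bond as long as
$|\ell|\geq w$ for all wall functions of that bond. On the walls we
define $\hat X$ by means of the right derivatives of the $f_{ij}$.

\begin{lemma}\label{Lem: piecewise affine}
For every $\Phi\in\cB$ and $\varepsilon>0$ there is a $\hat\Phi$ as in
\eqref{Eq: piecewise affine} such that:
\begin{enumerate}
\item\label{Item: close} $\|\hat\Phi_w-\Phi\|_{C^1}<\varepsilon$ for all
small $w$, and all walls are $\mu$-null.
\item\label{Item: walls} On $O$ the inner wall functions are affine in
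the pair, with non-zero leafwise linear parts. Any two of them have
either disjoint walls or non-proportional leafwise linear parts.
\item\label{Item: velocities} On each cell the velocity of the pair is a
constant vector. Any two different such vectors are linearly
independent.
\item\label{Item: transversal} In $U$ we have $\hat X(\ell)\neq0$ at
almost every point of each inner wall $\{\ell=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $M$ in a Euclidean space by a map which is affine on the two
balls, and approximate each $\Phi_i$ in $C^1$ by a polynomial in the
ambient coordinates. Every polynomial is a sum of one-variable
polynomials in linear forms $\alpha_{ij}(\sigma)+\alpha'_{ij}(\sigma')$.
The rank of $\Pi$ is at least $2$, so after a small change of these
forms the leafwise linear parts of all $\alpha_{ij},\alpha'_{ij}$ are
non-zero and pairwise non-proportional on each ball. This gives
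item~\ref{Item: walls}. Next replace the one-variable polynomials by
fine piecewise affine interpolations, whose nodes are not atoms of the
distribution of the corresponding form under $\mu$. This gives
item~\ref{Item: close} for small $\zeta$.

The term $\zeta$ adds the same arbitrary small leafwise vector
$v_\zeta$ to the velocity of the pair in all cells. In $U$ it changes no
other velocity. Item~\ref{Item: velocities} excludes finitely many lines
of vectors $v_\zeta$. The function $\hat X(\ell)$ changes by the
constant $\dd\ell(v_\zeta)$, and only countably many of its level sets
have positive measure in the wall. Thus item~\ref{Item: transversal}
excludes countably many hyperplanes.
\end{proof}

From now on $\hat\Phi$ is as in Lemma~\ref{Lem: piecewise affine}, for
some $\Phi\in\cU$ and small $\varepsilon$. Then
\begin{align}\label{Eq: standing 1}
  \partial_\xi\hat H_\Lambda\geq c>0\,,\qquad\hat X(b)\geq c>0
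  \qquad\textrm{almost everywhere on }U\,.
\end{align}
Let $\dd H,\dd H'$ be the leafwise differentials of $\hat H_\Lambda$
with respect to the pair in two cells with different velocities. They
are linearly independent by item~\ref{Item: velocities}. After an
arbitrarily small change of $(\xi,\xi',b)$ we may therefore assume that
\begin{align}\label{Eq: standing 2}
  (\dd H\wedge\dd H')(\xi,\xi')\neq0
  \qquad\textrm{for any two such cells.}
\end{align}
The next lemma shows that it suffices to work inside the cells.

\begin{lemma}\label{Lem: across the walls}
Let $\varphi$ be regular, with $\varphi(\hat X(f))=0$ for all
$f\in\Cloc$. Suppose that $\varphi(\hat Y(G))=0$ whenever $G\in\Cc(U)$
is supported in a cell. Then $\varphi(\hat Y(F))=0$ for all
$F\in\Cc(U)$.
\end{lemma}
\begin{proof}
Let $U'$ be obtained from $U$ by removing the non-inner walls of the
bonds in $\Lambda$. These walls are null and do not involve the pair, so
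they can be cut off by functions which $\hat Y$ annihilates. It is
therefore enough to treat $F\in\Cc(U')$.

Consider the points of $U'$ which lie on two inner walls, or on one
inner wall $\{\ell=0\}$ with $\hat X(\ell)=0$. They form a negligible
set by Lemma~\ref{Lem: piecewise affine}. By
Lemma~\ref{Lem: microcanonical}, applied to the plane spanned by $\xi$
and $\xi'$, we may assume that $F$ is supported near a point on exactly
one inner wall, with $\hat X(\ell)\neq0$.

The smooth expressions for $\hat H_\Lambda$ on the two sides of this
wall differ by a constant multiple of $\ell$. Hence $\hat X(\ell)$ and
$\hat Y(\ell)$ are smooth across it, and so is
$R:=\hat Y(\ell)/\hat X(\ell)$. Let $g_r:=g(\ell/r)$, where
$g\in\Cc(\RR)$ equals $1$ near $0$. Then $\hat Y(g_r)=R\hat X(g_r)$, and
the two assumptions give
\begin{align*}
  \varphi(\hat Y(F))=\varphi(\hat Y(Fg_r))
  =\varphi\big(g_r[\hat Y(F)-\hat X(FR)]\big)\,.
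\end{align*}
The right-hand side tends to $0$ as $r\to0$, because the wall is null.
\end{proof}

\subsection{An Explicit Perturbation}
\label{Sec: perturbation}

Fix $G_1,\dots,G_k\in\Cc(U)$, each non-zero and supported in a cell. Fix
also an open set $D$, with smooth boundary and $\overline D\subset O$,
which contains the projections of their supports to the pair. We shall
perturb $\hat\Phi_w$ inside $D$.

\paragraph{Parameters.}
The construction depends on $\eta,\kappa,h\in(0,1)$, on a time $T\geq1$
and on integers $n,m$. They are chosen in this order, with $\eta$,
$\kappa$ and $h/\kappa$ small and $T,n,m$ large. We set
\begin{align*}
  a:=\eta h\,,\qquad\vartheta:=\frac{h}{6n}\,,\qquad B:=2m^3\,,\qquad
  \delta_i:=B^{-i-2}\,,\qquad J:=B^{m+3}\,.
\end{align*}
Constants $C,c>0$ do not depend on $\kappa,h,T,n,m$. The symbols
$o(\cdot)$ and $\mathcal O(\cdot)$ refer to the limit $m\to\infty$ with
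the other parameters fixed.

All interactions below lie in a fixed bounded subset of $\cB$, so all
spins move with speed at most $C$. Hence there is $r=C\vartheta$ such
that, within a time $6\vartheta$, the pair and the wall functions change
by at most $r/2$. We take $w:=r/2$, and we fix $\chi\in\Cc(D)$ with
$0\leq\chi\leq1$ and $\chi=1$ at distance at least $r/2$ from
$\partial D$. Let $Z_r$ be the event that the pair lies in $D$ and
either is within distance $r$ of $\partial D$, or $|\ell|\leq r$ for
some inner wall function. Then $\mu(Z_r)\to0$ as $r\to0$.

\paragraph{Coordinates.}
For each $i\leq k$ and each level $b_0\in\kappa(\ZZ+i/k)$ attained by
$b$ on $D$ we shall define a function $W$, which we call a
\defterm{device}. Let $v$ be the velocity of the pair in the cell of
$G_i$. In this cell $\hat Y$ is a constant vector $u\neq0$, with
$\dd H(u)=b(u)=0$. Moreover $b(v)>0$. Evaluating $b$ and $\dd H$ shows
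that $u$ is not a linear combination of $v$ and $X_b$. Thus there are
linear functions $p,q$ of the leafwise coordinates such that
\begin{align*}
  X_p=u\,,\qquad\{q,p\}=1\,,\qquad\{b,q\}=\{b,p\}=0\,,\qquad
  q(v)=p(v)=0\,.
\end{align*}
By \eqref{Eq: standing 2} we have $p(v')\neq0$ for the velocity $v'$ of
any cell with $v'\neq v$. Set $\tau:=(b-b_0)/b(v)$. The device will be a
function $W(\tau,q,p)$ supported in $0\leq\tau\leq3h$, and we add
$\chi W$ to the first component of $\hat\Phi_w$. Different devices have
disjoint supports, at distance at least $c\kappa$ from each other. Since
the two balls are disjoint, no device acts on a bond adjacent to a pair
which lies in $D$. Hence, near the device, outside $Z_{r/2}$ and in any
cell with velocity $v$, the pair obeys
\begin{align}\label{Eq: aligned motion}
  \dot\tau=1\,,\qquad\dot q=\partial_pW\,,\qquad\dot p=-\partial_qW\,.
\end{align}
In the rest of this subsection we describe the effect of $W$ under these
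equations.

\paragraph{Gates.}
For $0\leq i\leq3m$ we define the digits
$P_i:=\lfloor p/\delta_i\rfloor$ and $Q_i:=\lfloor q/\delta_i\rfloor$,
regarded as elements of $\ZZ/2\ZZ$. Let $\varsigma$ be a smooth
$1$-periodic function which vanishes within distance $1/B$ of $\ZZ$, has
derivative $1$ at distance at least $2/B$ from $\ZZ$, and satisfies
$|\varsigma^{(l)}|\leq CB^l$ for $l\leq2$. Given an interval of length
$\lambda$, let $\psi\geq0$ be a rescaled standard bump function of
integral one, supported in its middle third. A \defterm{gate} on this
interval is a function
\begin{align}\label{Eq: gate}
  \psi(\tau)\,\delta_i\,f(p)\,\delta_j\,\varsigma(p/\delta_j)\,,
\end{align}
where $f\in\{0,1\}$ is a function of $P_0,\dots,P_j$. We also allow the
same expression with $q$ in place of $p$ and the opposite sign. The
derivatives of order $l\leq2$ of a gate are bounded by
\begin{align}\label{Eq: gate bound}
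  C\delta_i\delta_j\lambda^{-1}\max\{\lambda^{-1},B/\delta_j\}^l\,.
\end{align}
The gate \eqref{Eq: gate} leaves $p$ unchanged. Outside a periodic set
of density at most $C/B$ it adds $\delta_if$ to $q$, and thereby adds
$f$ to $Q_i$ and preserves all other digits. We use gates in two ways.
\begin{enumerate}
\item For $|i-j|\leq1$ we can add $P_j$ to $Q_i$, or $Q_j$ to $P_i$.
Three such gates transpose two digits. A sequence of at most $Cm$ of
them therefore transposes any $P_i$ with $Q_{3m}$ and fixes the other
digits. We call this sequence an \defterm{exchange}.
\item A \defterm{table} occupies an interval of length $\lambda$,
divided into $J$ equal parts. The $l$-th part carries the gate
\eqref{Eq: gate} with $i=3m$, $j=m$ and $f=\omega(l,y)$. Here the
\defterm{address} $y$ is the list of values of a prescribed subfamily of
$P_1,\dots,P_m$, and the \defterm{entries} $\omega(l,y)\in\{0,1\}$ are
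free parameters. A table leaves $p$ unchanged. Outside a set of density
at most $C/B$ it adds to $Q_{3m}$ the sum $\sum_l\omega(l,y)$ modulo
$2$, which we call the \defterm{value} of the address. Its effect on the
other digits of $q$ will not matter.
\end{enumerate}
The value of an address is spread over many entries so that a pair
moving with the wrong velocity cannot learn it, \textit{cf.}
Lemma~\ref{Lem: reading}.

\paragraph{Blocks.}
We call $(P_1,\dots,P_m)$ the \defterm{word} of the pair. For
$1\leq j\leq n$ let $\tau_j:=(6j-3)\vartheta$. The $j$-th
\defterm{block} occupies $|\tau-\tau_j|\leq3\vartheta$, and is arranged
as follows according to the value of $\tau-\tau_j$.
\begin{enumerate}
\item The interval $[-3\vartheta,0]$ is empty.
\item The interval $[0,\vartheta/2]$ contains $m$ rounds. The $i$-th
round consists of an exchange of $P_i$ and $Q_{3m}$, a table of length
$\vartheta/(4m)$ addressed by the other $m-1$ letters of the word, and a
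second exchange of $P_i$ and $Q_{3m}$. An address of one of these tables
is called a \defterm{switch}.
\item The interval $[\vartheta,2\vartheta]$ contains one table, addressed
by the whole word. Its addresses are called \defterm{tags}. Each of the
intervals $[\vartheta/2,\vartheta]$ and $[2\vartheta,3\vartheta]$
contains an exchange of $P_0$ and $Q_{3m}$.
\end{enumerate}
The gates in the exchanges are given length at least $c\vartheta/m^2$.

The \defterm{ideal action} of a block is the following. The $i$-th round
adds to $P_i$ the value of the switch named by the other letters. This
maps an input word bijectively to an output word. Then the value of the
tag named by the output is added to $P_0$. The $m$ switches which are
used form the \defterm{path} of the input. Every switch lies on exactly
two paths. The gates preserve area and commute with integer translations
of $(q,p)$. Hence every step of a block acts as described, except for
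initial values in a periodic set of density at most $Cm^2/B=o(1)$. We
call these initial values \defterm{faulty}.

\paragraph{The device.}
Let $S$ be the sum of the gates of all $n$ blocks, and let $S'$ be a
second copy with its own entries. Let $\varsigma_*$ be smooth and
$2\delta_0$-periodic, with $|\varsigma_*|\leq\delta_0$,
$|\varsigma_*'|\leq1$ and $|\varsigma_*''|\leq CB/\delta_0$, and such
that $\varsigma_*'(p)=(-1)^{P_0}$ outside a set of density at most
$C/B$. With the bump function $\psi$ of $[h,2h]$ we set
\begin{align}\label{Eq: device}
  W(\tau,q,p):=S(\tau,q,p)+a\,\psi(\tau)\varsigma_*(p)-S'(3h-\tau,q,p)\,.
\end{align}
The middle term gives the pair a kick $asu$, up to $o(1)$, where
$s:=\varsigma_*'(p)$. The first term makes $s$ unpredictable from the
past. The last term plays the same role for the reversed flow.

Let $\omega$ denote the collection of all entries of all devices, and
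let $\Phi_\omega$ be the resulting smooth interaction. By
\eqref{Eq: gate bound}, the gates in the exchanges have $C^1$ norm
$\mathcal O(1/m)$ and $C^2$ norm $\mathcal O(B^4)$, while those in the
tables have $C^2$ norm $\mathcal O(B^{8-m})$. Hence, uniformly in
$\omega$,
\begin{align}\label{Eq: norms}
  \|S\|_{C^1}+\|S'\|_{C^1}=o(1)\,,\qquad
  \|\Phi_\omega-\hat\Phi_w\|_{C^1}\leq C_0\eta+o(1)\,,\qquad
  \|\Phi_\omega\|_{C^2}=\mathcal O(B^4)\,,
\end{align}
where $C_0$ depends on none of the parameters.

The rounds of a block form a butterfly network. We shall need the
following version of the edge-isoperimetric inequality for the discrete
cube.

\begin{lemma}\label{Lem: butterfly}
Fix $\omega$ and a block. Give each input word $y$ a multiplicity
$n_y\in\ZZ_{\geq0}$, with sum at most $\mathcal N\geq1$. Then
\begin{align*}
  \sum_{\mathrm{switches}}\min\{n_y,n_{y'}\}
  \leq\tfrac12\mathcal N\log_2\mathcal N\,,
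\end{align*}
where $y,y'$ are the two inputs whose paths contain the switch.
\end{lemma}
\begin{proof}
We first show by induction on $m$ that a set of $l$ inputs shares at
most $\frac12l\log_2l$ switches. Split the set according to the last
letter into parts of sizes $l_0,l_1$. That letter does not change before
the last round. Thus the two parts run through disjoint networks with
$m-1$ rounds, and then share at most $\min\{l_0,l_1\}$ switches in the
last round. Concavity of the binary entropy function gives
\begin{align*}
  l_0\log_2l_0+l_1\log_2l_1+2\min\{l_0,l_1\}\leq l\log_2l\,,
\end{align*}
which completes the induction. Now apply this to the sets
$\{y\,|\,n_y\geq j\}$ and sum over $j\geq1$.
\end{proof}

\subsection{Randomness of the Kicks}

For each $\omega$ let $\varphi_\omega\in\cS_K(\Phi_\omega)$ be
arbitrary. All estimates will be uniform in this choice. Let $V$ be the
torus of side $L:=B^5$, so that $|V|$ is polynomial in $m$. We choose
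$\omega$ uniformly at random, then choose $\sigma(0)$ with law
$(\varphi_\omega)_V$, and let $\sigma(t)$ be its trajectory on $M^V$
under $\Phi_\omega$. The corresponding expectation is $\EE$. We write
$\EE_0$ for the expectation when $\sigma(0)$ has law $\mu$ instead. In
that case $\sigma(t)$ has law $\mu$ and is independent of $\omega$, for
each fixed $t$. By \eqref{Eq: entropy inequality}, every bounded random
variable $R$ satisfies
\begin{align}\label{Eq: change of measure}
  \EE R\leq K|V|+\log\EE_0e^R\,.
\end{align}
Moreover, for each $\omega$ and $t$, Lemma~\ref{Lem: rare events}
applies to the law of $\sigma(t)$.

We fix one device and study its term $S$. The pair of $\sigma^x$ is
called the pair at $x$.

\begin{definition}\label{Def: traversal}
A \defterm{traversal} of block $j$ is a site $x$ together with a time
$t$ such that $\sigma^x(t)\notin Z_r$ lies in a cell with velocity $v$,
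and its pair lies in $D$ and has $\tau=\tau_j$.
\end{definition}

By the choice of $r$, Equation~\eqref{Eq: aligned motion} then holds
during $[t-3\vartheta,t+3\vartheta]$, which we regard as the duration of
the traversal. Thus a traversal has an input word, and it may or may not
be faulty. There are $\mathcal O(|V|)$ traversals with
$t\in[-1,T+1]$. We order them by time, and break ties by a fixed order
of the sites.

Whenever the pair at $x$ lies in $D$ and in block $j$, one of the
following holds.
\begin{enumerate}
\item[(a)] $\sigma^x\in Z_{2r}$, or the pair is making a faulty
traversal.
\item[(b)] The pair is making a non-faulty traversal.
\item[(c)] $\sigma^x\notin Z_{2r}$ lies in a cell with velocity
$v'\neq v$.
\end{enumerate}
Time spent in case (a) is called \defterm{exceptional}. Let $\cE_j$ be
the exceptional time spent in block $j$ during $[-2,T+2]$, summed over
all sites. For fixed $\omega$ the faulty traversals stay in a subset of
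$D$ of measure $o(1)$. Lemma~\ref{Lem: rare events} shows that their
expected total duration, and hence their expected number, is $o(|V|)$.
The same lemma gives
\begin{align}\label{Eq: exceptional time}
  \sum_{j=1}^n\EE\,\cE_j
  \leq\frac{CT|V|}{\log(1/\mu(Z_{2r}))}+o(|V|)\,.
\end{align}

The interaction $\Phi_\omega$ is affine in the entries. An entry is
\defterm{touched} when the pair at some site lies in the support of the
term which that entry multiplies. The \defterm{tube} of a switch or tag
$y$ is the set of points of $D$ which have address $y$ and whose $\tau$
lies in the interior of the interval of the table. Different tubes are
disjoint.

\begin{lemma}\label{Lem: reading}
Let $m$ be large and consider a switch or tag in a table of length
$\lambda$. Suppose that all its entries are touched during
$[t_1,t_2]\subseteq[-1,T+1]$. Then, during $[t_1-\vartheta/2,t_2]$,
either a non-faulty traversal spends positive time in its tube, or the
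exceptional time spent in its tube is at least $c\lambda$.
\end{lemma}
\begin{proof}
When the $l$-th entry is touched, $\tau$ lies in the middle third of the
$l$-th part of the table, and $p$ has distance at least $\delta_m/B=1/J$
from $\delta_m\ZZ$. Speeds are bounded. Therefore, during the preceding
time $2c\lambda/J$, the pair was in the tube and in the $l$-th part. The
parts are disjoint, so the total time spent in the tube is at least
$2c\lambda$.

It remains to bound the contribution of case (c). Within time
$\vartheta$ of a moment of this kind we have $\dot p=p(v')+o(1)$, and so
$|\dot p|\geq c$. The values which $p$ takes on the tube form a set of
measure at most $C2^{-m}$. The total contribution is therefore at most
$C2^{-m}|V|T/\vartheta$, which is less than $c\lambda$ for large $m$.
\end{proof}

\begin{remark}[Exploration]\label{Rmk: exploration}
The entries of $S$ can be revealed gradually. Fix a time $t_0$, and
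suppose that $\sigma(t_0)$ and all entries not belonging to $S$ are
given. The trajectory is then determined until the first moment at which
an unrevealed entry is touched. We reveal that entry and continue. At
any moment we may also reveal further entries, selected on the basis of
what has been seen so far. Under $\EE_0$ the unrevealed entries remain
independent and uniform. We call a switch or tag \defterm{known} if all
its entries have been revealed. The values of the unknown switches and
tags are then independent and uniform as well.
\end{remark}

A traversal with time in $[-1,T+1]$ is called a \defterm{repetition} if
an earlier such traversal of the same block, at any site, has the same
input. The next lemma is the main step of the proof. It rests on the
fact that a block hides its input: to reproduce a given output, the
system would have to guess the values of many switches.

\begin{lemma}\label{Lem: repetitions}
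The expected number of repetitions in block $j$ is at most
$C\,\EE\,\cE_j/\vartheta+o(|V|)$.
\end{lemma}
\begin{proof}
For a repetition at time $t'$, let its predecessor be the last earlier
traversal with the same input, at time $t$. Different repetitions have
different predecessors. We may thus discard the repetitions whose
predecessor is faulty. We shall use the grid of times
$t_0\in\vartheta\ZZ\cap[-2,T+2]$, whose size does not depend on $m$.

\begin{description}
\item[$\boxed{t'-t\leq2\vartheta\colon}$] Choose a grid time
$t_0\in[t-\vartheta,t]$. At time $t_0$ both traversals are in the empty
part of the block, at different sites and with the same word. Let
$R(t_0)$ be the number of pairs in $D$ at time $t_0$, minus the number
of different words among them. At most $R(t_0)$ repetitions are assigned
to $t_0$.

Two pairs in $D$ have no site in common. Under $\mu$, a pair lies in $D$
and has a prescribed word with probability at most $C2^{-m}$. Matching
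each repeated word with its first occurrence, we get
$\mu(R(t_0)\geq l)\leq(C|V|^22^{-m})^l$. Hence
$\EE_0e^{mR(t_0)/4}\leq2$ for large $m$, and
\eqref{Eq: change of measure} gives $\EE R(t_0)=o(|V|)$.

\item[$\boxed{t'-t>2\vartheta\colon}$] For each grid time $t_0$ we run
the exploration of Remark~\ref{Rmk: exploration} from $t_0$ to $T+1$. At
the time of each traversal of block $j$ we reveal all switches on its
path. We say that the traversal is a \emph{hit} if at least $m/2$ of
these switches were unknown, and its ideal output is the word of some
pair which was in $D$ at time $t_0$.

An input and an output determine both the switches on the path and their
values. Under $\EE_0$ each traversal is therefore a hit with conditional
probability at most $|V|2^{-m/2}$. For large $m$, the number $R'(t_0)$
of hits satisfies
\begin{align*}
  \EE_0e^{mR'(t_0)/4}
  \leq\big(1+|V|2^{-m/2}e^{m/4}\big)^{\mathcal O(|V|)}\leq2\,,
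\end{align*}
so that $\EE R'(t_0)=o(|V|)$. We discard the repetitions which are hits
for some grid time.

Consider a remaining repetition and choose a grid time
$t_0\in[t+\vartheta,t+2\vartheta]$. At that time the word of the
predecessor is the common ideal output of the two traversals. Since
$t_0<t'$ and the repetition is not a hit, more than $m/2$ switches on
its path were already known in the exploration from $t_0$. Each of them
was either revealed for an intermediate traversal, or had all its
entries touched during $[t_0,t']$. By Lemma~\ref{Lem: reading}, each of
them has one of the following properties:
\begin{enumerate}
\item[(i)] it lies on the path of a traversal strictly between the
predecessor and the repetition;
\item[(ii)] the exceptional time spent in its tube during $[t,t']$ is at
least $c\vartheta/m$.
\end{enumerate}
In case (i) the intermediate traversal has a different input, so it
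follows the other path through the switch.

Let $n_y$ be the number of traversals with input $y$, and let
$\mathcal N=\mathcal O(|V|)$ bound their sum. The repetitions of a given
input correspond to disjoint gaps in the ordered list of traversals.
Hence a switch with inputs $y,y'$ occurs in case (i) at most
$2\min\{n_y,n_{y'}\}$ times. For the same reason each exceptional moment
is counted at most twice in case (ii). By Lemma~\ref{Lem: butterfly},
the number of remaining repetitions is at most
\begin{align*}
  \frac2m\Big(\mathcal N\log_2\mathcal N
  +\frac{Cm\,\cE_j}{\vartheta}\Big)
  =\frac{2C\cE_j}{\vartheta}+o(|V|)\,,
\end{align*}
because $\log\mathcal N=\mathcal O(\log m)$.\qedhere
\end{description}
\end{proof}

Let $G$ be the function among $G_1,\dots,G_k$ to which our device
belongs. Fix a compact neighbourhood $\cK$ of $\supp G$ and a compact
neighbourhood $\cK'$ of $\cK$, both inside the part of $U$ which lies in
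the cell of $G$ and has pair in $D$. Set $\kappa':=\kappa/b(v)$. For
small $\kappa$, a trajectory which meets $\supp G$ stays in $\cK$, and
one which meets $\cK$ stays in $\cK'$, for a time $2\kappa'$ in both
directions. For large $n$ the set $\cK'$ is disjoint from $Z_{2r}$.

A \defterm{passage} through the device is a site $x$ together with a
time $t\in[0,T]$ such that $\sigma^x(t)\in\cK$ and its pair has
$\tau=0$. Since $3h<\kappa'$, the pair then crosses the whole device
according to \eqref{Eq: aligned motion}, and makes one traversal of each
block. We write
\begin{align*}
  \sigma^-:=\sigma^x(t)\,,\qquad\sigma^+:=\sigma^x(t+3h)\,,
\end{align*}
and we denote by $s\in[-1,1]$ the constant value of $\varsigma_*'(p)$
during $h\leq\tau\leq2h$.

\begin{proposition}\label{Prop: unbiased}
Let $\gamma$ be a measurable local function with $|\gamma|\leq1$. If $n$
and then $m$ are large enough, then
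\begin{align*}
  \EE\Big|\sum_{\mathrm{passages}}s\,\gamma(\sigma^-)\Big|
  \leq C|V|\sqrt{T/h}\,.
\end{align*}
The same bound holds with $\gamma(\sigma^+)$ in place of
$\gamma(\sigma^-)$, provided $\gamma$ vanishes outside $\supp G$. The
expected number of passages with $s^2\neq1$ is $o(|V|)$.
\end{proposition}
\begin{proof}
Call a passage faulty if one of its traversals is faulty, or if
$s\neq(-1)^{P_0}$ during the kick. In the latter case the pair spends a
time $h$ in a set of measure $o(1)$. By Lemma~\ref{Lem: rare events} the
expected number of faulty passages is $o(|V|)$, which proves the last
claim.

We run the exploration from $t_0=0$. At the start of each passage we
follow the ideal action of all $n$ blocks on its word, and reveal first
the switches and then the $n$ tags which are used. This determines an
ideal sign $\bar s=\pm1$, equal to $s$ unless the passage is faulty.
Call the passage \emph{fresh} if one of its tags was unknown. The tags
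do not influence the word, so under $\EE_0$ the ideal sign of a fresh
passage is conditionally uniform. There are at most
$\mathcal N:=2T|V|/h$ passages. The sum $R$ of
$\bar s\gamma(\sigma^-)$ over the fresh ones therefore satisfies
$\EE_0e^{\alpha|R|}\leq2e^{\alpha^2\mathcal N/2}$ for all $\alpha>0$.
Applying \eqref{Eq: change of measure} with $\alpha=\sqrt{h/T}$ we find
$\EE|R|\leq C|V|\sqrt{T/h}$.

We now count the passages which are not fresh. Let $j$ minimize
$\EE\,\cE_j$. Discard the faulty passages, and those whose traversal of
block $j$ has the same input as another traversal with time in
$[-1,T+1]$. The remaining passages have pairwise different tags in block
$j$. Suppose that one of them is not fresh. Then either this tag was
revealed for an earlier passage, which must be faulty, or all its
entries were touched before the passage started. In the second case no
non-faulty traversal has visited its tube by then, as it would have the
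same input. By Lemma~\ref{Lem: reading} the tube carries exceptional
time at least $c\vartheta$.

Together with Lemma~\ref{Lem: repetitions} and
Equation~\eqref{Eq: exceptional time}, this bounds the expected number
of passages which are not fresh by
\begin{align*}
  \frac{C\,\EE\,\cE_j}{\vartheta}+o(|V|)
  \leq\frac{CT|V|}{n\vartheta\log(1/\mu(Z_{2r}))}+o(|V|)\,.
\end{align*}
Here $n\vartheta=h/6$, while $r\to0$ as $n\to\infty$. Hence the
right-hand side is at most $|V|$ for large $n$ and $m$, and the first
claim follows.

For the second claim consider $t\mapsto\sigma(T+3h-t)$, a trajectory of
$-\Phi_\omega$ whose initial law obeys the same entropy bound. By
\eqref{Eq: device}, the whole argument applies to it with $-v$,
$3h-\tau$ and $S'$ in place of $v$, $\tau$ and $S$. Its passages which
start in $\supp G$ are exactly the original passages which end there,
and they have the same $s$.
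\end{proof}

\subsection{The Convex Set of Stationary States}

Averaging over the table now produces a single interaction which works
for all states at once.

\begin{proposition}\label{Prop: inside the cells}
Let $\varepsilon,\varepsilon'>0$. There are $w\leq\varepsilon'$ and a
smooth interaction $\Phi'$ with
$\|\Phi'-\hat\Phi_w\|_{C^1}\leq\varepsilon$, such that
$\Phi'-\hat\Phi_w$ is supported in a set of measure at most
$\varepsilon'$ and
\begin{align*}
  \sum_{i=1}^k|\varphi(\hat Y(G_i))|\leq\varepsilon'
  \qquad\forall\varphi\in\cS_K(\Phi')\,.
\end{align*}
\end{proposition}
\begin{proof}
Fix $\eta$ with $C_0\eta\leq\varepsilon/2$, \textit{cf.}
\eqref{Eq: norms}. Let $\varphi_\omega$ maximize the above sum over
$\cS_K(\Phi_\omega)$. We estimate $\EE|\varphi_\omega(\hat Y(G))|$ for
$G=G_i$, recalling that $\hat Y(G)=\partial_uG$.

By Lemma~\ref{Lem: propagation}, Equation~\eqref{Eq: norms} and the
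choice $L=B^5$,
\begin{align*}
  \EE|\varphi_\omega(\partial_uG)|
  \leq\frac{1}{T|V|}\,\EE\Big|\sum_{x\in V}\int_0^T
  \partial_uG(\sigma^x(t))\,\dd t\Big|+o(1)\,.
\end{align*}
All devices Poisson commute with $b$, so on $\cK'$ the function $b$
increases at the constant rate $b(v)$. The passages at one site through
the devices of $G$ are therefore at least $\kappa'$ apart, and exactly
$\kappa'$ apart near $\supp G$. Comparing the integral with a Riemann
sum gives
\begin{align}\label{Eq: Riemann sum}
  \EE|\varphi_\omega(\partial_uG)|
  \leq\frac{\kappa'}{T|V|}\,\EE\Big|\sum\partial_uG(\sigma^-)\Big|
  +C\kappa+o(1)\,.
\end{align}
The sum runs over the passages through all devices of $G$. There are at
most $C/\kappa$ such devices, and at most $CT|V|/\kappa$ passages in
total.

During a passage the configuration stays in $U$. By
Definition~\ref{Def: datum}, no device acts on any other bond which
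meets $\Lambda$. Integrating the derivative of $G$ along the passage,
and using \eqref{Eq: device} and \eqref{Eq: norms}, we obtain
\begin{align}\label{Eq: one passage}
  G(\sigma^+)=\big(G+3h\hat X(G)\big)(\sigma^-)
  +as\,\partial_uG(\sigma^-)+\Delta\,.
\end{align}
We always have $|\Delta|\leq Ch$. Suppose that $|\ell(\sigma^-)|>\kappa$
for all wall functions of the bonds which meet $\Lambda$. Then
$\hat\Phi_w=\hat\Phi$ on these bonds throughout the passage, and
$\hat X(G)$ varies by at most $Ch$. In this case
$|\Delta|\leq Ch^2+o(1)$. Each of the other passages is followed by a
time $\kappa'$ during which $|\ell|\leq C\kappa$ for one of these wall
functions. By Lemma~\ref{Lem: rare events} their expected number is at
most $\varpi(\kappa)T|V|/\kappa'$, where $\varpi(\kappa)\to0$ as
$\kappa\to0$, independently of the later parameters.

Multiply \eqref{Eq: one passage} by $s/a$ and sum over the passages. For
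each device, Proposition~\ref{Prop: unbiased} bounds the sums of
$sG(\sigma^+)$ and of $s(G+3h\hat X(G))(\sigma^-)$, and allows us to
replace $s^2$ by $1$. Since $a=\eta h$, Equation~\eqref{Eq: Riemann sum}
becomes
\begin{align*}
  \EE|\varphi_\omega(\hat Y(G))|
  \leq C\Big(\kappa+\varpi(\kappa)+h+\frac{1}{h^{3/2}T^{1/2}}\Big)
  +o(1)\,.
\end{align*}
The devices are supported in a set of measure at most $Ch/\kappa$.
Choosing $\kappa,h,T,n,m$ in this order, we make this measure, the width
$w$ and $\EE\sum_i|\varphi_\omega(\hat Y(G_i))|$ smaller than
$\varepsilon'$. Then $\Phi':=\Phi_\omega$ has the required properties
for at least one $\omega$.
\end{proof}

\begin{proposition}\label{Prop: open and dense}
For all $F\in\Cc(U)$ and $\varepsilon_0>0$, the set of $\Phi\in\cU$ such
that $|\varphi(Y^\Phi(F))|<\varepsilon_0$ for every
$\varphi\in\cS_K(\Phi)$ is open and dense in $\cU$.
\end{proposition}
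\begin{proof}
It is open by \eqref{Eq: closed graph}. Let $\Phi\in\cU$, let
$\varepsilon$ be small and take $\hat\Phi$ from
Lemma~\ref{Lem: piecewise affine}. We arrange \eqref{Eq: standing 2} by
a change of $(\xi,\xi',b)$ so small that $Y^{\Phi'}(F)$ changes by less
than $\varepsilon_0/2$ whenever
$\|\Phi'-\Phi\|_{C^1}\leq2\varepsilon$.

Let $G_1,G_2,\dots$ be $C^1$-dense among the functions in $\Cc(U)$ which
are supported in a cell. Apply Proposition~\ref{Prop: inside the cells}
to $G_1,\dots,G_k$ with $\varepsilon'=1/k$, and call the result
$\Phi_k$. For large $k$ it lies within $2\varepsilon$ of $\Phi$. Suppose
that for all large $k$ there is $\varphi_k\in\cS_K(\Phi_k)$ with
$|\varphi_k(Y^{\Phi_k}(F))|\geq\varepsilon_0/2$. Pass to a subsequence
converging to a $K$-regular state $\varphi$.

For $f\in\Cloc$, the functions $X^{\Phi_k}(f)$ are uniformly bounded,
and they agree with $\hat X(f)$ outside local events whose measure tends
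to $0$. Moreover $\hat X(f)$ is continuous outside a closed null set.
Lemma~\ref{Lem: rare events} therefore gives
\begin{align*}
  \varphi(\hat X(f))=\lim_k\varphi_k(X^{\Phi_k}(f))=0\,,
\end{align*}
and in the same way $|\varphi(\hat Y(F))|\geq\varepsilon_0/2$. On the
other hand $\varphi(\hat Y(G_i))=0$ for all $i$. This contradicts
Lemma~\ref{Lem: across the walls}. Hence some $\Phi_k$ within
$2\varepsilon$ of $\Phi$ belongs to the set.
\end{proof}

We can now state and prove the ergodic hypothesis.

\begin{theorem}\label{Thm: main}
Let $(M,\Pi)$ be a compact unimodular Poisson manifold of constant
positive rank and let $d\geq1$. For all $\Phi$ in a dense $G_\delta$
subset of $\cB=C^1(M\times M)^d$ the following hold.
\begin{enumerate}
\item\label{Item: main flow} Hamilton's equations on $M^{\ZZ^d}$ have a
unique global solution for every initial configuration, and define a
continuous flow $\Psi_t$.
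\item\label{Item: main ergodic} Every regular stationary state is a
mixture of KMS states. More precisely, almost every component in its
ergodic decomposition under translations is an $(X^\Phi,\beta)$-KMS
state for some $\beta\in\RR$. In particular, a translation ergodic
regular state is stationary if and only if it is a KMS state.
\item\label{Item: main approach} For every regular state $\varphi$, each
limit point of
\begin{align*}
  \frac1T\int_0^T\varphi\circ\Psi_t^*\,\dd t\,,\qquad T\to\infty\,,
\end{align*}
is a mixture of KMS states, and has the same energy per site as
$\varphi$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider the local data for the $d$ bonds $\{0,e_i\}$ in which the $U_x$
belong to a countable base and $\xi,\xi',b$ are rational. For each of
them let $F$ run through a countable $C^1$-dense subset of $\Cc(U)$, and
let $K$ and $1/\varepsilon_0$ run through the positive integers. The
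union of the set in Proposition~\ref{Prop: open and dense} with
$\cB\setminus\overline{\cU}$ is open and dense in $\cB$. Let $\Phi$ lie
in the intersection of these countably many sets with the set of
Lemma~\ref{Lem: generic dynamics}. Then item~\ref{Item: main flow}
holds.
\begin{description}
\item[\ref{Item: main ergodic}] Let $\varphi$ be regular and stationary.
Fix a window, and a point at which the spins are pairwise distinct and
the pair has velocity $v\neq0$. Consider the $(\xi,\xi')$ such that
$\partial_\xi H_\Lambda>0$ at this point and $\xi,\xi',v$ are linearly
independent. They form a non-empty open set, since the pair has at least
four leafwise coordinates. Each rational element of this set extends to
one of our data, with $\Phi\in\cU$ and with $U$ a neighbourhood of the
point. Hence $\varphi(Y^\Phi_{\xi,\xi'}(F))=0$ for all $F$ supported
near the point.

The field $Y^\Phi_{\xi,\xi'}$ is linear in $\xi\wedge\xi'$, and finitely
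many of these bivectors span the second exterior power. Thus $\varphi$
is microcanonical for the bond near the point. By translation invariance
this holds for all bonds, and
Proposition~\ref{Prop: microcanonical implies KMS} applies.

\item[\ref{Item: main approach}] By Lemma~\ref{Lem: generic dynamics},
the time averages and their limit points are regular and have the same
energy per site as $\varphi$. The value of the time average on
$X^\Phi(f)$ is $(\varphi(f\circ\Psi_T)-\varphi(f))/T$. Hence the limit
points are stationary, and item~\ref{Item: main ergodic}
applies.\qedhere
\end{description}
\end{proof}

The theorem also gives information about interactions which are not
generic. We call a state $\varphi$ \defterm{stable} for $\Phi$ if there
is a $K$ with the following property: for every sequence of smooth
interactions $\Phi_n\to\Phi$ in $\cB$ there are states
$\varphi_n\in\cS_K(\Phi_n)$ which converge to $\varphi$. In contrast to
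\cite{AGGL76}, the perturbations are translation invariant rather than
local, and nothing is assumed about clustering in time.

\begin{corollary}\label{Cor: stability}
Let $\Phi\in\cB$ be any interaction with $\mu(N_\Phi)=0$. Then every
stable state is a mixture of KMS states.
\end{corollary}
\begin{proof}
Choose $\Phi_n'\to\Phi$ as in Theorem~\ref{Thm: main}. By
\eqref{Eq: closed graph} there are smooth $\Phi_n\to\Phi$ such that
$\cS_K(\Phi_n)$ lies within distance $1/n$ of $\cS_K(\Phi_n')$, for a
fixed metric on the states. Hence a stable state $\varphi$ is regular,
and is a limit of mixtures of KMS states of the $\Phi'_n$. Along a
subsequence the mixing measures converge to a measure $\pi$ with
barycentre $\varphi$.

Each $\nu\in\supp\pi$ is a limit of translation invariant
$(X^{\Phi_n'},\beta_n)$-KMS states. If $(\beta_n)$ has a bounded
subsequence, then $\nu$ is a KMS state for $\Phi$. Otherwise
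$\nu(gX^\Phi(f))=0$ for all $f,g$, so that $\nu(N_\Phi)=1$. Since
$\varphi(N_\Phi)=0$, the states of the second kind form a $\pi$-null
set.
\end{proof}

\section{Examples}
\label{Sec: examples}

We illustrate the results with two examples. The first shows that the
genericity assumption in Theorem~\ref{Thm: main} cannot be dropped. The
second shows that, for Poisson manifolds, KMS states cannot be replaced
by Gibbs states.

\subsection{The Classical Heisenberg Model}

Let $M=\mathbb{S}^2$ with its area form, and let
$\Phi_i(\sigma,\sigma')=-\sigma\cdot\sigma'$. The total magnetization is
conserved. Hence, for $\lambda\neq0$, the product state whose one-site
density is proportional to $e^{\lambda\sigma^{(3)}}$ is regular and
stationary. It is translation ergodic and is not a Gibbs state of any
$\beta\Phi$. By Remark~\ref{Rmk: symplectic} the ergodic hypothesis
fails for this model. By Theorem~\ref{Thm: main} it holds for
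nearest-neighbour interactions arbitrarily close to $\Phi$ in $C^1$.

The velocity of a spin vanishes only when that spin and the sum of its
neighbours are linearly dependent. Thus $\mu(N_\Phi)=0$, and
Corollary~\ref{Cor: stability} shows that the above product states are
not stable.

For $d=1$ we obtain a complete answer. In this case every interaction in
$\cB$ has a unique Gibbs state $\varphi_\beta$ at each $\beta$,
\textit{cf.} \cite[Ch.~8]{Geo11}. By Remark~\ref{Rmk: symplectic} the
Gibbs states of $\beta\Phi_n$, for $\Phi_n\to\Phi$, are uniformly
regular, and their limit points satisfy \eqref{Eq: KMS}. They therefore
converge to $\varphi_\beta$. It follows that a translation ergodic state
of the Heisenberg chain is stable if and only if it is one of the
$\varphi_\beta$. Likewise, every regular stationary state of a generic
chain has the form $\int\varphi_\beta\,\dd\pi(\beta)$ for a probability
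measure $\pi$ on $\RR$.

\subsection{Spins in the Cosymplectic Torus $\mathbb{T}^3$}

Let $M=\mathbb{T}^3$ with the Poisson structure
$\Pi_c=\partial_{\theta_1}\wedge
(\partial_{\theta_2}+c\,\partial_{\theta_3})$ studied in \cite{DW}. It
has constant rank $2$ and preserves Haar measure, so
Theorem~\ref{Thm: main} applies for every $c\in\RR$.

For irrational $c$, Haar measure is the only normalized positive Poisson
trace, by unique ergodicity of the irrational linear flow. The proof of
\cite[Thm.~1]{DV} uses the non-degeneracy of the bracket only through
this uniqueness. Hence the KMS states are again the Gibbs states, and
the regular stationary states of a generic interaction are mixtures of
Gibbs states.

For $c=p/q$ the angle $p\theta_2-q\theta_3$ is a Casimir. Consider a
product state whose one-site density is a smooth, positive and
non-constant function of this angle. It is regular and satisfies the KMS
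condition with $\beta=0$, so it is stationary for every interaction. It
is not a Gibbs state of any $\beta\Phi$ with $X^\Phi\neq0$. Thus the
dependence on the symplectic foliation found in \cite{DW} persists in
the stationary states of the infinite system, and the KMS condition
accounts for it.

\end{document}
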